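\documentclass{amsart}
\usepackage{amssymb}
\usepackage[all]{xy}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{theorem}{Theorem}
\theoremstyle{remark}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand\Ch{\operatorname{Ch}}
\newcommand\ind{\operatorname{ind}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\HF{\operatorname{HF}}
\newcommand\Wh{\operatorname{Wh}}
\newcommand\GL{\operatorname{GL}}
\newcommand\BU{\operatorname{BU}}
\newcommand\vol{\operatorname{vol}}
\newcommand\sign{\operatorname{sign}}
\newcommand\bbB{\mathbb B}
\newcommand\bbC{\mathbb C}
\newcommand\bbQ{\mathbb Q}
\newcommand\bbR{\mathbb R}
\newcommand\bbZ{\mathbb Z}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cF{\mathcal F}
\newcommand\cH{\mathcal H}
\newcommand\cI{\mathcal I}
\newcommand\cL{\mathcal L}
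\newcommand\bA{\mathbf A}

\begin{document}
\title[Floer cohomology and the odd index]
{Floer cohomology, polylogarithms and the odd families index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a family of first order self-adjoint elliptic pseudodifferential
operators with base $Y.$ Add to its quadratic form a lower order nonlinear
term, invariant under the $N$th roots of unity, such that approximate
critical points obey an a priori bound. The Floer cohomology groups then
form a flat bundle over $Y,$ with eigenbundles $\HF^\zeta.$ We prove that
their Borel regulator classes are given by the index formula
\begin{equation}
\beta_k(\HF^\zeta)=\pm\Big(N^k\cL_{k+1}(\zeta)+\frac{\chi-1}{N}\,\cL_{k+1}(1)\Big)
\Ch_{2k+1}(\ind(A)).
\tag{*}\label{star}\end{equation}
Here $\cL_{k+1}$ is the real polylogarithm and $\chi$ is the Euler
characteristic, assumed non-zero if $N=1.$ For the cohomology of a bundle of
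closed manifolds the Borel classes vanish, by the theorem of Bismut and Lott,
so the odd index measures exactly the failure of that theorem in Floer
theory. In degree three, \eqref{star} equates the hyperbolic volume of the
monodromy with a dilogarithm times the class of the index gerbe, and this
bounds the number of critical points from below. In every odd degree greater
than one we construct families for which both sides are non-zero.
\end{abstract}

\maketitle

\section*{Introduction}

Two index theorems for families take their values in the odd cohomology of
the base. The first concerns self-adjoint elliptic operators. Their index
lies in $K^1$ \cite{AS}, and Melrose and Rochon \cite{MR} obtain its Chern
character as the differential of an eta form on the bundle of invertible
perturbations. The second, due to Bismut and Lott \cite{BL}, concerns the flat
bundle formed by the cohomology of the fibres. With unitary coefficients its
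Borel regulator classes vanish, the primitive being the analytic torsion form.
Floer theory involves both objects, since the cohomology groups form a flat
bundle and the Hessians form a self-adjoint elliptic family. The index of the
Hessians is known as an obstruction to treating Floer theory by
finite-dimensional means \cite{CJS}, \cite{Do}. The purpose of this paper is
to show that it determines the Borel classes of Floer cohomology.

Consider a fibration of closed manifolds, with connected base and fibres of
positive dimension, a Hermitian bundle $E$ over the total space, and a family
of operators
\begin{equation}
\xymatrix{Z\ar@{-}[r]&M\ar[d]^{\phi}\\ &Y,}\qquad
A\in\Psi^1(M/Y;E)\ \text{ self-adjoint and elliptic.}
\label{family}\end{equation}
Let $\cH\longrightarrow Y$ be the bundle of Sobolev spaces
$\cH_y=H^{1/2}(Z_y;E).$ Fix $N\ge1$ and let the group $G$ of $N$th roots of
unity act on $\cH$ by scalar multiplication. By a \emph{nonlinearity} we mean
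a continuous $G$-invariant function $\Phi:\cH\longrightarrow\bbR$ which is
$C^1$ on the fibres and has completely continuous gradient. That is, in a
local trivialization, $\nabla\Phi_{y_n}(u_n)\to\nabla\Phi_y(u)$ in norm
whenever $y_n\to y$ and $u_n\to u$ weakly. Integrals over $Z_y$ of invariant
potentials of subcritical growth are examples. We study the functionals
\begin{equation}
f_y(u)=\tfrac12\langle A_yu,u\rangle_{L^2}+\Phi_y(u)
\label{functional}\end{equation}
under the a priori bound that, for some constants $c,$ $r>0,$
\begin{equation}
\|u\|\ge r\Longrightarrow\|\nabla f_y(u)\|\ge c\qquad\forall\ y\in Y.
\label{bound}\end{equation}
The Floer cohomology of $f_y,$ with complex coefficients, is then defined by
finite-dimensional approximation. It forms a graded flat bundle $\HF$ over
$Y,$ whose Euler characteristic is denoted $\chi.$ For $\zeta^N=1$ let
$\HF^\zeta$ be the subbundle on which the generator $e^{2\pi i/N}$ of $G$ acts
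by $\zeta.$

The Borel, or Kamber--Tondeur, classes of a flat bundle $\cF$ are represented,
for any Hermitian metric $g,$ by the closed real forms
\begin{equation}
\beta_k(\cF)=\frac{1}{2\,i^k(2k+1)!}\Tr\big((g^{-1}\nabla g)^{2k+1}\big),
\label{borel}\end{equation}
with the alternating sum understood if $\cF$ is graded. For $|\zeta|=1$ and
$k\ge1$ set
\begin{equation*}
\cL_{k+1}(\zeta)=\operatorname{Re}\Big(i^{-k}\sum_{n\ge1}\frac{\zeta^n}{n^{k+1}}\Big).
\end{equation*}
Our main result is the following index formula.

\begin{theorem}\label{main}
Suppose that \eqref{functional} satisfies \eqref{bound} and that $\chi\neq0;$
the latter is automatic if $N\ge2,$ since $\chi\equiv1$ modulo $N.$ Then $A$
has no spectral flow and, for all $k\ge1$ and all $N$th roots of unity $\zeta,$
\begin{equation}
[\beta_k(\HF^\zeta)]=\epsilon_k
\Big(N^k\cL_{k+1}(\zeta)+\frac{\chi-1}{N}\,\cL_{k+1}(1)\Big)\Ch_{2k+1}(\ind(A))
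\label{formula}\end{equation}
in $H^{2k+1}(Y;\bbR).$ The sign $\epsilon_k=\pm1$ depends only on $k$ and on
conventions.
\end{theorem}

The left side depends only on the monodromy of the nonlinear problem. The
right side depends, apart from the integer $\chi,$ only on the principal symbol
of $A.$ When $\HF$ has rank one the left side vanishes, and \eqref{formula}
becomes a vanishing statement for the index. The mechanism behind that case is
known. It is B\"okstedt's theorem \cite{Bo} on Waldhausen's rigid tube map
\cite{W2}, which has been applied to Lagrangian Gauss maps by Kragh \cite{Kr}
and by Abouzaid, Courte, Guillermou and Kragh \cite{ACGK}, and studied through
higher torsion in \cite{Ig} and \cite{AIS}. What is new here is the identity
for arbitrary monodromy, together with the existence of families for which
neither side vanishes.

The proof compares the eta form and the torsion form on a common space,
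\begin{equation}
\xymatrix{
\Sigma\ar[d]&\bbZ\times\BU\ar@{-}[d]\\
B\ar[r]\ar[dr]_{p}&\cA\ar[d]\\
&Y.}
\label{scheme}\end{equation}
Here $\cA$ is the bundle of invertible self-adjoint smoothing perturbations of
$A,$ and $B$ is a compact manifold approximating a component of it. Over $B$
the index is trivial, and Floer cohomology is carried by a bundle $\Sigma$ of
closed hypersurfaces in a sphere. The eta form is a primitive of
$p^*\Ch(\ind(A))$ and half the torsion form of $\Sigma$ is a primitive of
$p^*\beta_k(\HF^\zeta).$ On a sphere in the fibre of $\cA$ their ratio is the
constant in \eqref{formula}. This by itself leaves an indeterminacy, made up of
products and Massey products of lower classes, which is removed by applying
the argument to a large Cartesian power of the family.

The hypersurfaces are constructed in \S\ref{Hyper} and the flat bundle $\HF$
in \S\ref{Floer}. The required properties of torsion forms are collected in
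\S\ref{Torsion} and the constant is computed in \S\ref{Suspension}. The two
primitives are compared in \S\ref{Trans} and Theorem~\ref{main} is proved in
\S\ref{Proof}. The degree three part is interpreted in terms of the index
gerbe in \S\ref{Gerbe}, where it is used to count solutions. Finally, families
with non-zero index are constructed in \S\ref{Examples}.

\section{Isolating hypersurfaces}\label{Hyper}

We begin in finite dimensions. Fix constants $0<c\le R$ and write $\bbB_R$ for
the closed ball of radius $R.$ On any Euclidean space set
\begin{equation*}
\rho(u)=\kappa(R^2-|u|^2),\qquad\sigma(u)=2\max(\rho(u),0)^{3/2},
\end{equation*}
where $\kappa$ is chosen so that $\sigma(0)=cR/4.$ Then $\sigma$ is $C^1$ and
\begin{equation}
\nabla\sigma(u)=-\ell(u)u,\qquad0\le\ell<1,\qquad|\nabla\sigma|<c/2.
\label{sigma}\end{equation}

\begin{definition}
A $C^1$ function $h$ on the ball $\bbB_R$ of a Euclidean space $V$ is
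\emph{admissible} if $|h|<\sigma$ at every point where $|\nabla h|\le c/2.$
\end{definition}

This condition is open in the $C^1$ topology. In this section $h$ is smooth
and admissible, and is extended to $V$ with compact support. We use the Conley
index, with its continuation and product properties, as in \cite{Co} and
\cite{Sa}.

\begin{lemma}\label{pair}
The orbits of $-\nabla h$ whose limit sets lie in $\bbB_R$ form an isolated
invariant set, with index pair
\begin{equation*}
\Pi=\{u\in\bbB_R;\ |h|\le\sigma\},\qquad\Pi^-=\{u\in\bbB_R;\ h=-\sigma\}.
\end{equation*}
\end{lemma}

\begin{proof}
At a point of $\bbB_R$ where $h=\pm\sigma$ we have
$|\nabla h|>c/2>|\nabla\sigma|,$ so $h\mp\sigma$ has negative derivative along
the flow. Limit sets consist of critical points, so an orbit of the given type
begins and ends in $\{|h|<\sigma\}.$ If it met the sphere $|u|=R$ then $h<0$
at the first such time and $h>0$ at the last, which is impossible since $h$
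decreases. It therefore stays in $\{|h|<\sigma\}.$ Thus these orbits form the
maximal invariant subset of $\Pi,$ and this lies in the interior. The same
derivative condition shows that $\Pi^-$ is the set of points at which orbits
leave $\Pi$ immediately.
\end{proof}

Denote the \v Cech cohomology of this index by
\begin{equation*}
\cI^*(h)=H^*(\Pi,\Pi^-;\bbC)=H_c^*(\{-\sigma<h\le\sigma\};\bbC).
\end{equation*}
It is unchanged if the constants are altered, provided that $h$ remains
admissible and the ball contains the same critical points. In a family these
groups form a local system by continuation, but the pairs $(\Pi,\Pi^-)$ need
not form a fibre bundle. To obtain a bundle we add a variable and set
\begin{equation}
F(u,w)=h(u)+w^3-3\rho(u)w\quad\text{on }V\times\bbR.
\label{cubic}\end{equation}
This is a form of the doubling construction for generating functions, see
\cite{ACGK}.

\begin{lemma}\label{hyper}
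The closure $U(h)$ of $\{F\le0\}$ in the sphere $(V\times\bbR)\cup\{\infty\}$
is a smooth compact domain. For a smooth family of admissible functions these
domains form a fibre bundle, and there is an isomorphism of local systems
\begin{equation*}
\widetilde H^*(U(h))\cong\cI^*(h)
\end{equation*}
which commutes with isometries preserving $h.$
\end{lemma}

\begin{proof}
At a critical point of $F$ we have $|u|\le R,$ $w=\pm\sqrt\rho,$
$\nabla h=\pm\nabla\sigma$ and $F=h\mp\sigma.$ By \eqref{sigma} and
admissibility, $|h|<\sigma$ there, so $0$ is a regular value. Outside a compact
set $\{F\le0\}$ agrees with the half-space $\{w\le0\}.$ The first two claims
follow.

The cubic $w^3-3\rho w$ has, for $\rho>0,$ a local maximum $\sigma$ at
$w=-\sqrt\rho$ and a local minimum $-\sigma$ at $w=\sqrt\rho.$ Hence the fibre
of $\{F\le0\}$ over $u$ is a closed half-line, together with a disjoint compact
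interval exactly when $-\sigma<h\le\sigma.$ The union of these intervals is the
open subset of $\{F\le0\}$ defined by $|u|<R,$ $h>-\sigma$ and $w>-\sqrt\rho,$
and it maps properly onto $\{-\sigma<h\le\sigma\}.$ A closed half-line has no
compactly supported cohomology, so by the Leray spectral sequence neither does
the union of the half-lines. Thus $H^*_c(\{F\le0\})\cong\cI^*(h).$ The same
argument applies to a family over an interval and is compatible with
restriction to the fibres, so it identifies parallel transport with
continuation.
\end{proof}

Now let $V$ be Hermitian, of complex dimension $n,$ and let $h$ be
$G$-invariant. In order to obtain an odd-dimensional manifold set
$\hat h(u,t)=h(u)+t^2/2$ on $V\oplus\bbR.$ When $\hat h$ is admissible, write
\begin{equation*}
\Sigma(h)=\partial U(\hat h)\subset S^{2n+2}.
\end{equation*}
The extra variable is attracting, so $\cI^*(\hat h)=\cI^*(h).$ By the
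Mayer--Vietoris sequence and Alexander duality,
\begin{equation}
H^q(\Sigma(h))^\zeta\cong\cI^q(h)^\zeta\oplus
\big(\,\overline{\cI^{2n+1-q}(h)^\zeta}\,\big)^*
\label{alexander}\end{equation}
as flat bundles. If $\zeta=1$ there is an additional trivial summand in degrees
$0$ and $2n+1,$ where the monodromy is finite. Passing to the conjugate dual
changes the sign of \eqref{borel}, and the second summand appears with the
opposite parity. So, for the metrics induced by \eqref{alexander},
\begin{equation}
\beta_k(H^*(\Sigma(h))^\zeta)=2\beta_k(\cI^*(h)^\zeta).
\label{twice}\end{equation}

\section{The Floer bundle}\label{Floer}

Give $\cH_y$ the inner product $\langle(1+A_y^2)^{1/2}u,v\rangle_{L^2}$ and set
\begin{equation*}
L=A(1+A^2)^{-1/2},\qquad C=(1+A^2)^{-1/2}.
\end{equation*}
Then $\nabla f=L+\nabla\Phi$ and $L^2+C^2=1,$ where $C$ is compact with dense
range. There are local unitary trivializations of $\cH$ in which $L$ and $C$
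are norm continuous. Integrating $\nabla\Phi$ along rays shows that $\Phi$ is
weakly sequentially continuous, so $f$ is bounded on bounded sets. With $c$ and
$r$ as in \eqref{bound}, set $\delta=\min(1,c/4)$ and choose $R\ge c$ so large
that
\begin{equation}
\sigma(u)>1+c^2+\sup_{y\in Y,\ \|v\|\le r}|f_y(v)|\quad\text{for }|u|\le r+c.
\label{radius}\end{equation}

A finite-dimensional complex subspace $V\subset\cH_y,$ with orthogonal
projection $P,$ is called \emph{adapted} if
\begin{equation*}
\|[L,P]\|<\varepsilon,\qquad\|(1-P)C\|<\varepsilon.
\end{equation*}
This is an open condition, satisfied by all large spectral subspaces of $A_y.$
A function on $V$ is \emph{close to} $f$ if it and its gradient differ from
$f|_V$ and $\nabla(f|_V)$ by less than $\delta$ on $\bbB_R.$

\begin{lemma}\label{galerkin}
If $\varepsilon$ is small enough then the following hold for all $y\in Y.$
\begin{itemize}
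\item[(i)] If $V$ is adapted and $h$ is close to $f$ then $h$ and $\hat h$ are
admissible, and the critical points of $h$ in $\bbB_R$ lie in $\bbB_r.$
\item[(ii)] If $V\subset V'$ are adapted then the compression of $L$ to
$V'\ominus V$ is invertible. If $\xi^\pm$ are its positive and negative
subspaces and
\begin{equation}
Q(z_+,z_-)=\tfrac12(|z_+|^2-|z_-|^2)\quad\text{on }\xi^+\oplus\xi^-,
\label{quadratic}\end{equation}
then $f|_V\oplus Q$ and $f|_{V'}$ differ by less than $\delta/3$ in
$C^1(\bbB_R).$
\end{itemize}
\end{lemma}

\begin{proof}
First, $\Phi\circ P\to\Phi$ in $C^1(\bbB_R)$ as $\varepsilon\to0,$ uniformly in
$y$ and $V.$ To see this it suffices to consider sequences with
$\varepsilon_n\to0,$ $y_n\to y$ and $u_n\to u$ weakly. Since $C_y$ has dense
range, $P_n\to1$ strongly. So $P_nu_n\to u$ weakly, and both
$\Phi(P_nu_n)-\Phi(u_n)$ and $P_n\nabla\Phi(P_nu_n)-\nabla\Phi(u_n)$ tend to
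zero.

It follows that $\|(1-P)\nabla f\|<\delta$ on $V\cap\bbB_R$ for small
$\varepsilon.$ If $h$ is close to $f$ and $|\nabla h(u)|\le c/2$ then
$\|\nabla f(u)\|<c,$ so $|u|<r.$ Now (i) follows from \eqref{radius}. For (ii),
$L$ is block diagonal on $V\oplus(V'\ominus V)$ up to $O(\varepsilon),$ and the
square of its compression to $V'\ominus V$ is $1+O(\varepsilon^2).$ Together
with the first paragraph this gives the estimate.
\end{proof}

The smooth invariant functions close to $f$ form a non-empty convex set, so
they define a single group $\cI^*(V).$ These groups form a local system on the
space of pairs $(y,V)$ with $V$ adapted. For $V\subset V',$
Lemma~\ref{galerkin}(ii), the product formula and the complex orientation of
$\xi^-$ give equivariant suspension isomorphisms
\begin{equation}
\cI^q(V)\cong\cI^{q+2\dim\xi^-}(V')
\label{susp}\end{equation}
which commute with continuation. They are transitive. Indeed, for
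$V\subset V'\subset V''$ the two quadratic forms obtained on $V''\ominus V$
differ by $O(\varepsilon),$ and all the functions involved are close to $f.$

Any finite-dimensional subspace of $\cH_y$ lies in an adapted one, as is seen by
rotating a large spectral subspace slightly. So the adapted subspaces are
directed by inclusion.

\begin{definition}
The \emph{Floer cohomology} $\HF_y$ is the limit of the groups $\cI^*(V)$ under
\eqref{susp}. If it is non-zero, the grading is shifted by an even integer so
that the lowest non-zero degree is $0$ or $1.$
\end{definition}

\begin{proposition}\label{flat}
The spaces $\HF_y$ form a flat bundle whose pull-back to the space of adapted
pairs is $\cI^*,$ up to even shifts of degree. If $\HF\ne0$ then $A$ has no
spectral flow. The Floer bundle of a direct sum of two families, over the
product of the bases, is the exterior tensor product of their Floer bundles.
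\end{proposition}

\begin{proof}
A continuous family $V_y$ of adapted subspaces near $y_0$ trivializes $\HF$ by
continuation. Given two such families, choose an adapted subspace containing
both at $y_0$ and extend it to contain either one nearby. Since \eqref{susp}
commutes with continuation, we may therefore assume that the two families agree
at $y_0.$ For $y$ near $y_0$ the two subspaces are then joined by a short path
inside their sum, and so inside one adapted subspace. Continuation along this
path is thus the identification used to define $\HF_y,$ and the two
trivializations agree.

Let $d(y,\lambda)$ be the lowest degree in which $\cI^*$ is non-zero for a large
spectral subspace with lower end $\lambda\notin\operatorname{spec}(A_y).$ By
\eqref{susp} this does not depend on the upper end. It is locally constant in
$y,$ and for $\lambda'<\lambda$ the difference $d(y,\lambda')-d(y,\lambda)$ is
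twice the number of eigenvalues in between. So the spectral flow around every
loop vanishes.

Finally, a direct sum again satisfies \eqref{bound}. On a sum of large spectral
subspaces both the flow and the invariant set of Lemma~\ref{pair} are products.
\end{proof}

The definition of Floer groups through Conley indices of finite-dimensional
approximations goes back to Conley and Zehnder \cite{CZ}. It is developed in
\cite{GIP} and, for the Seiberg--Witten equations, in \cite{Ma}.

\section{Torsion forms}\label{Torsion}

Fix $k\ge1.$ Let $X\longrightarrow B$ be a bundle of closed odd-dimensional
manifolds and $\cF$ a flat unitary line bundle on $X.$ Let $T(X,\cF)$ be the
degree $2k$ part of the Bismut--Lott torsion form multiplied by
$-(8\pi)^kk!/(2k+1)!.$ By \cite[Theorem 3.23]{BL},
\begin{equation}
dT(X,\cF)=\beta_k(H^*(X;\cF)),
\label{BL}\end{equation}
where $H^*(X;\cF)$ is the flat bundle of fibrewise cohomology with its $L^2$
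metric. Adding the usual transgression between two metrics, we may and do
arrange that \eqref{BL} holds for any chosen metric. If $B$ is simply connected
we choose a parallel metric. The form is then closed, and by the anomaly formula
\cite[Theorem 3.24]{BL} its class $\tau(X,\cF)\in H^{2k}(B;\bbR)$ is an
invariant of the smooth bundle, natural under pull-back. We need three
properties of this class.

\begin{itemize}
\item[(T1)] If $X$ is cut into $X_1$ and $X_2$ by a bundle of hypersurfaces,
and $DX_i$ are the doubles, then
$\tau(X,\cF)=\frac12\tau(DX_1,\cF)+\frac12\tau(DX_2,\cF).$
\item[(T2)] If $X'$ has closed even-dimensional fibres and carries a flat
unitary line bundle $\cF'$ then
$\tau(X\times_BX',\cF\boxtimes\cF')=\chi(X')\,\tau(X,\cF).$
\item[(T3)] If $X$ is the circle bundle of a line bundle with Chern class $x,$
and $\cF$ has the root of unity $\zeta$ as its holonomy on the fibres, then
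$\tau(X,\cF)=\pm\cL_{k+1}(\zeta)x^k/k!,$ with a sign depending only on $k.$
\end{itemize}

The first follows from the gluing formula of Puchol, Zhang and Zhu
\cite{PZZ1}. That formula expresses the torsion of $X,$ modulo exact forms, as
the sum of the torsions of $X_1$ and $X_2,$ less those of the collar and of the
Mayer--Vietoris sequence. The last term vanishes in positive degree for parallel
metrics, and (T1) results from applying the formula to $X,$ $DX_1$ and $DX_2.$
Property (T2) is the product formula \cite[Proposition 3.28]{BL}. Property (T3)
is \cite[Corollary 4.14]{BL}; for $\zeta=1$ see also \cite[\S2]{PZZ2} and
\cite{Bu}.

Until the end of \S\ref{Trans} assume that
\begin{equation}
\text{either }\zeta\ne1\text{ or }N=1.
\label{cases}\end{equation}
Suppose $G$ acts on the fibres of $X,$ freely off the fixed set $X^G,$ and by
scalars for a complex structure on the normal bundle of $X^G.$ If $N=1$ set
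$T^\zeta(X)=T(X,\bbC).$ If $\zeta\neq1$ let $\widetilde X$ be the double of the
real blow-up of $X$ along $X^G.$ This is a closed manifold with a free action.
The group acts trivially on the cohomology of $X^G$ and of its normal sphere
bundle, so
\begin{equation*}
H^*(\widetilde X/G;\cF_\zeta)=H^*(\widetilde X)^\zeta
\cong H_c^*(X\setminus X^G)^\zeta\otimes\bbC^2\cong H^*(X)^\zeta\otimes\bbC^2,
\end{equation*}
where $\cF_\zeta$ is the flat line bundle defined by $\zeta.$ Set
$T^\zeta(X)=\frac12T(\widetilde X/G,\cF_\zeta).$ In both cases
\begin{equation}
dT^\zeta(X)=\beta_k(H^*(X)^\zeta).
\label{BLzeta}\end{equation}
Blow-up commutes with cutting and doubling along invariant hypersurfaces, so the
corresponding class $\tau^\zeta(X)$ satisfies (T1) for invariant decompositions.
For a line bundle $\gamma$ we have $S(\gamma)/G=S(\gamma^{\otimes N}),$ and (T3)
becomes
\begin{equation}
\tau^\zeta(S(\gamma))=\lambda\Ch_{2k}(\gamma),\qquad
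\lambda=\epsilon_k'N^k\cL_{k+1}(\zeta),
\label{circle}\end{equation}
where $\epsilon'_k=\pm1$ depends only on $k.$

Call a vector bundle \emph{standard} if it has the form $a=a_{\bbC}\oplus\bbR^j,$
with $G$ acting by scalars on the complex bundle $a_\bbC$ and trivially on
$\bbR^j.$

\begin{lemma}\label{spheres}
Let $a$ be standard of even rank and let $X'$ be a fibre product of sphere
bundles of standard bundles, of even fibre dimension. Then
\begin{equation*}
\tau^\zeta(S(a)\times_BX')=\chi(X')\,\lambda\Ch_{2k}(a_\bbC).
\end{equation*}
\end{lemma}

\begin{proof}
By the splitting principle we may assume that $a_\bbC$ is a sum of line bundles.
If $a_\bbC=0$ then $S(a)$ is a trivial bundle with trivial action, and both sides
vanish by (T2). If $a=\gamma$ is a line bundle then, since the action of $G$
extends to the circle, the map $(v,x)\longmapsto(v^{\otimes N},[v,x])$ identifies
\begin{equation*}
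(S(\gamma)\times_BX')/G\cong
S(\gamma^{\otimes N})\times_B\big((S(\gamma)\times_BX')/S^1\big).
\end{equation*}
The flat bundle comes from the first factor, so (T2) and \eqref{circle} apply. In
general write $a=\gamma\oplus a'$ and decompose $S(a)$ as
$S(\gamma)\times D(a')\cup D(\gamma)\times S(a').$ By (T1) the class to be
computed is
\begin{equation*}
\tfrac12\tau^\zeta\big(S(\gamma)\times S(a'\oplus\bbR)\times X'\big)+
\tfrac12\tau^\zeta\big(S(a')\times S(\gamma\oplus\bbR)\times X'\big),
\end{equation*}
and the result follows by induction on the rank of $a_\bbC.$
\end{proof}

\section{Torsion of a suspension}\label{Suspension}

Adding a non-degenerate quadratic form to a function only shifts the degree of
its index, but it changes the torsion of the associated hypersurface. This is
the source of the constant in \eqref{formula}.

\begin{proposition}\label{constant}
Let $\xi^\pm$ be Hermitian bundles over $S^{2k}$ with stably trivial sum and let
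$Q$ be as in \eqref{quadratic}. Let $h_0$ be a fixed smooth invariant function on
a Hermitian space $V_0,$ set $h=h_0\oplus Q$ and suppose that $\hat h$ is
admissible. If $\chi$ is the Euler characteristic of $\cI^*(h_0)$ then
\begin{equation}
\tau^\zeta(\Sigma(h))=2\epsilon'_k
\Big(N^k\cL_{k+1}(\zeta)+\frac{\chi-1}N\cL_{k+1}(1)\Big)\Ch_{2k}(\xi^+).
\label{value}\end{equation}
Moreover $\chi\equiv1$ modulo $N,$ and each element of $G\setminus\{1\}$ has
supertrace $1$ on $\cI^*(h_0).$
\end{proposition}

\begin{proof}
A $C^1$-small change of $h_0$ changes $\Sigma(h)$ by an isotopy. If $N\ge2$ the
origin is a critical point, and such a change makes $h_0=h_0(0)+|x|^2$ near it.
Away from the origin the action is free. So in all cases we may assume that
$h_0-\sigma$ is a Morse function on $\bbB_R\cap V_0,$ with a local minimum at the
origin if $N\ge2.$

Let $F$ be the function \eqref{cubic} for $\hat h,$ extended by a radial cutoff.
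Its critical points with negative value have $w=\sqrt\rho,$ which is a
non-degenerate minimum in $w,$ and correspond to the critical points of
$\hat h-\sigma$ in $\bbB_R.$ Since $0\le\ell<1$ in \eqref{sigma}, these have
$z_\pm=0$ and $t=0,$ so they are the critical points of $h_0-\sigma.$ At one of
index $i$ the negative and positive bundles of the Hessian of $F$ are
\begin{equation*}
\nu^-=\xi^-\oplus\bbR^i,\qquad\nu^+=\xi^+\oplus\bbR^{2\dim_\bbC V_0+2-i}.
\end{equation*}
For $N\ge2$ the bundles at the origin are the standard bundles $\nu^-=\xi^-$ and
$\nu^+=(\xi^+\oplus V_0)\oplus\bbR^2.$

Let $\psi\ge0$ be a radial cutoff equal to $1$ near $\bbB_R$ and consider the
domains $\{F+s\psi\le0\}$ as $s$ decreases from a large value to $0.$ Initially
$\hat h+s\psi>\sigma$ on $\bbB_R,$ so the boundary is the graph of a compactly
supported function. Its closure is therefore isomorphic to
$S(V_0\oplus\xi^+\oplus\xi^-\oplus\bbR^2),$ for which $\tau^\zeta=0$ by
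Lemma~\ref{spheres}. The whole construction is invariant under the structure
group of $\xi^\pm.$ By the equivariant Morse lemma, each critical point
contributes a fibrewise handle, and on the boundary $S(\nu^-)\times D(\nu^+)$ is
replaced by $D(\nu^-)\times S(\nu^+).$ By (T1) the resulting change is
\begin{equation}
\tfrac12\tau\big(S(\nu^-\oplus\bbR)\times S(\nu^+)\big)-
\tfrac12\tau\big(S(\nu^-)\times S(\nu^+\oplus\bbR)\big).
\label{surgery}\end{equation}
Here $\tau$ means $\tau^\zeta$ for the fixed critical point. For a free orbit,
counted once, it means the torsion with trivial coefficients.

By Lemma~\ref{spheres}, \eqref{surgery} equals
$\lambda(\Ch_{2k}(\xi^+)-\Ch_{2k}(\xi^-))=2\lambda\Ch_{2k}(\xi^+)$ at the fixed
point. At a free orbit of index $i$ the same lemma, for the trivial group, gives
$2(-1)^i\epsilon_k'\cL_{k+1}(1)\Ch_{2k}(\xi^+).$ Let $e$ be the sum of the signs
$(-1)^i$ over the free orbits. If $N=1$ then $e=\chi,$ and \eqref{value}
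follows. If $N\ge2$ the handle decomposition and Lemma~\ref{hyper} show that the
virtual representation $\cI^*(h_0)$ is the trivial representation plus $e$ times
the regular one. So $\chi=1+Ne,$ and all the claims follow.
\end{proof}

For the higher torsion of Igusa and Klein, the analogue of Lemma~\ref{spheres}
for bundles of lens spaces is found in \cite{Ig} and \cite{GIO}. With trivial
coefficients, \eqref{value} can also be deduced from Bunke's calculation
\cite{Bu} of the torsion for compact structure groups.

\section{Transgression}\label{Trans}

Taking the direct sum with $(1+A^2)^{1/2}$ and its negative changes neither the
index nor the Floer bundle. So assume from now on that the spectrum of $A$ is
unbounded above and below. Following \cite{MR}, consider the space $\cA$ over $Y$
with fibres
\begin{equation*}
\cA_y=\{A_y+q;\ q\in\Psi^{-\infty}(Z_y;E),\ q^*=q,\ A_y+q\text{ invertible}\}.
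\end{equation*}
It is locally trivial. Indeed, if $A'$ is a local section, then for $y$ near $y_0$
the operator $g=((A'_y)^{-1}A'_{y_0})^{1/2}$ of order zero satisfies
$g^*A'_yg=A'_{y_0}.$ The perturbations supported in finite spectral subspaces $V$
are dense among the self-adjoint smoothing operators. By \cite{Pa}, $\cA_y$ is
therefore weakly equivalent to the limit over $V$ of the spaces of invertible
Hermitian operators on $V,$ which is $\bbZ\times\BU.$ Let $\xi$ denote the
tautological class, given by the positive subspace in $V.$

Let $\varrho$ be a real Schwartz function with $\varrho(0)=1.$ The map
$A+q\longmapsto A+it+\varrho(t)q$ takes $\cA$ into the bundle of invertible
suspended perturbations, on which the eta form of \cite{MR} is defined. By
\cite[Theorem 1]{MR} the differential of that form is the pull-back of a
representative of $\Ch(\ind(A)).$ By \cite[Corollary 1]{MR} its restriction to a
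fibre represents, in positive degrees, the even Chern character of the loop
obtained on dividing by a fixed perturbation. For $q$ supported in $V$ this loop
is the image of $\xi$ under the Bott map. So, given closed forms $a_j$
representing $\Ch_{2j+1}(\ind(A))$ for $j\ge1,$ we obtain, after adding forms from
the base, $2j$-forms $\eta_j$ on $\cA$ with
\begin{equation}
d\eta_j=a_j,\qquad[\eta_j|_{\cA_y}]=\pm\Ch_{2j}(\xi),
\label{eta}\end{equation}
where the signs are universal.

\begin{proposition}\label{primitives}
Suppose that $\HF\ne0$ and that \eqref{cases} holds, and fix a metric on
$\HF^\zeta.$ There are a compact manifold with boundary $B,$ a smooth map
$B\longrightarrow\cA$ over a map $p:B\longrightarrow Y,$ and an embedded
$2k$-sphere $S\subset B$ on which $p$ is constant, with the following properties.
\begin{itemize}
\item[(i)] The map $\Omega^*(Y)[\eta_1,\eta_2,\dots]\longrightarrow\Omega^*(B)$
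is an isomorphism on cohomology in degrees at most $2k+1,$ and $\int_S\eta_k=1.$
\item[(ii)] There is a $2k$-form $T$ on $B$ such that
\begin{equation*}
dT=p^*\beta_k(\HF^\zeta),\qquad
\int_ST=\epsilon_k\Big(N^k\cL_{k+1}(\zeta)+\frac{\chi-1}N\cL_{k+1}(1)\Big),
\end{equation*}
where $\epsilon_k=\pm1$ depends only on $k.$
\end{itemize}
\end{proposition}

\begin{proof}
There is no spectral flow, by Proposition~\ref{flat}, so a component $\cA_0$ of
$\cA$ has connected fibre, weakly equivalent to $\BU.$ By \eqref{eta} the forms
$\eta_j$ have basic differentials and restrict to polynomial generators of the
cohomology of the fibre. Hence $\pi_1(Y)$ acts trivially on that cohomology, and
comparison of spectral sequences shows that $\Omega^*(Y)[\eta_1,\eta_2,\dots]$
computes $H^*(\cA_0;\bbC).$ Choose a $2k$-sphere in the fibre of $\cA_0$ over a
point $y_0,$ on which $\eta_k$ has integral $1,$ consisting of perturbations
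supported in one adapted spectral subspace $V_0.$ The space $\cA_0$ has the weak
homotopy type of a complex with finite skeleta. Take for $B$ a thickening of a
finite complex which contains this sphere and maps to $\cA_0$ by a
$(2k+2)$-connected map. This proves (i).

Over $B$ there is a tautological perturbation $q.$ The operator $C(A+q)$ is
self-adjoint and invertible on $p^*\cH,$ and $J=\sign(C(A+q))$ differs from $L$
by a compact operator. The two eigenbundles of $J$ have infinite-dimensional
fibres, so they admit continuous orthonormal frames \cite{DD}. Let $V$ be spanned
by the first $n$ vectors of each frame and let $P$ be the projection onto it. Then
$P$ commutes with $J.$ As $n\to\infty$ the operators $(1-P)C$ and $(1-P)(L-J)$
tend to zero in norm, uniformly on $B$ by Dini's theorem. So $V$ is adapted for
large $n.$

Identify $V$ with a trivial bundle by the frames, and choose a smooth family $h$
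of invariant functions on it which are close to $f.$ By Proposition~\ref{flat},
$\cI^*(h)\cong p^*\HF.$ Use the metric pulled back from $Y$ and set
\begin{equation*}
T=\tfrac12T^\zeta(\Sigma(h)).
\end{equation*}
Then $dT=p^*\beta_k(\HF^\zeta)$ by \eqref{twice} and \eqref{BLzeta}. The metric is
parallel along $S,$ so $\int_ST$ is half the value of $\tau^\zeta(\Sigma(h)|_S).$

Along $S$ the subspace $V_0$ is $J$-invariant, and $J=\sign(L)$ on its
complement. For large $n$ the subbundle $V_0'=PV_0\subset V$ is $J$-invariant and
arbitrarily near $V_0,$ so it is adapted. On $V\ominus V_0'$ the operator $L$ is
near $J,$ so the bundles $\xi^\pm$ of Lemma~\ref{galerkin}(ii) are isomorphic to
the eigenbundles of $J$ there. The eigenbundles of $J$ in $V$ are trivial. Hence
$\xi^+\oplus\xi^-$ is stably trivial and $\Ch_{2k}(\xi^+)=-\Ch_{2k}(\xi).$
Identify $V'_0$ with $V_0$ by the unitary part of $P.$ Then $f|_{V_0'}$ is
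arbitrarily near the fixed function $f_{y_0}|_{V_0}$ in $C^1(\bbB_R).$ If $h_0$ is
a smooth invariant approximation to the latter, it follows that $h_0\oplus Q$ is
close to $f$ on $V|_S.$ Linear interpolation with $h$ gives
$\Sigma(h)|_S\cong\Sigma(h_0\oplus Q),$ and (ii) follows from
Proposition~\ref{constant} and \eqref{eta}.
\end{proof}

\section{Index formula: Proof of Theorem~\ref{main}}\label{Proof}

Let $\cB\subset\Omega^*(Y)$ consist of the constants, a complement to the exact
forms in degree one, and all forms of higher degree. This is a differential
subalgebra with the same cohomology as $Y,$ and
$\cB^{\otimes m}\longrightarrow\Omega^*(Y^m)$ is a quasi-isomorphism. For $x$ in
the positive degree part $\cB^+$ let $\bar x\in\cB^{\otimes m}$ be the sum of its
pull-backs from the $m$ factors.

\begin{lemma}\label{power}
Let $m\ge2k+1$ and give $\cB^{\otimes m}[\eta_1,\eta_2,\dots]$ the differential
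$d\eta_j=\bar a_j.$ Suppose $b\in\cB^{2k+1}$ is closed and $\bar b=dT'$ in this
algebra. If the constant $\mu$ is the coefficient of $\eta_k$ in $T'$ then
$[b]=\mu[a_k].$
\end{lemma}

\begin{proof}
Averaging over permutations of the factors preserves both the equation and $\mu,$
so we may assume that the coefficients of $T'$ are symmetric. Write
$T'=t_0+\sum_jt_j\eta_j$ modulo terms at least quadratic in the $\eta_j.$ The part
of the equation not involving the $\eta_j$ is
\begin{equation}
\bar b=dt_0+\mu\bar a_k+\sum_{j<k}t_j\bar a_j,
\label{products}\end{equation}
where $t_j$ has positive degree $2k-2j.$

The map $x\longmapsto\bar x$ extends to a homomorphism of differential algebras
from the free graded commutative algebra $\operatorname{Sym}(\cB^+)$ to the
symmetric part of $\cB^{\otimes m}.$ Filter the target by the number of tensor
factors which lie in $\cB^+.$ For $l\le m$ the leading term of
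$\bar x_1\cdots\bar x_l$ is a positive multiple of the symmetrization of
$x_1\otimes\dots\otimes x_l\otimes1\otimes\dots\otimes1.$ So the homomorphism maps
$\operatorname{Sym}^{\le m}(\cB^+)$ bijectively onto the target, and in particular
it is an isomorphism in degrees at most $m.$ Thus \eqref{products} holds in
$\operatorname{Sym}(\cB^+).$ Projection onto $\operatorname{Sym}^1(\cB^+)=\cB^+$
commutes with $d$ and annihilates the last sum, so $b-\mu a_k$ is exact.
\end{proof}

Now take $m=2k+1$ and consider over $Y^m$ the family
\begin{equation*}
f_{y_1}(u_1)+\dots+f_{y_m}(u_m),
\end{equation*}
with the diagonal action of $G.$ It has the form \eqref{functional} on the disjoint
union of the fibres, and the Chern character of its index is represented by the
forms $\bar a_j.$ Its Floer bundle is $\HF^{\boxtimes m},$ with Euler
characteristic $\chi^m.$

Let $\chi_l$ be the supertrace of $e^{2\pi il/N}$ on $\HF,$ for $0\le l<N.$ By
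Proposition~\ref{constant}, $\chi_0=\chi$ and $\chi_l=1$ otherwise, so none of
these numbers vanish. Traces of positive even powers of $g^{-1}\nabla g$ are zero,
and hence
\begin{equation*}
\beta_k(\cF\boxtimes\cF')=\chi(\cF')\beta_k(\cF)+\chi(\cF)\beta_k(\cF')
\end{equation*}
for graded flat bundles with the product metric. It follows that
$\beta_k((\HF^{\boxtimes m})^\zeta)=\bar b_\zeta,$ where the closed forms $b_\zeta$
on $Y$ are determined by
\begin{equation}
\sum_\zeta\zeta^lb_\zeta=\chi_l^{m-1}\sum_\zeta\zeta^l\beta_k(\HF^\zeta),\qquad
0\le l<N.
\label{fourier}\end{equation}
Set
\begin{equation*}
\mu_m(\zeta)=\epsilon_k\Big(N^k\cL_{k+1}(\zeta)+\frac{\chi^m-1}N\cL_{k+1}(1)\Big).
\end{equation*}
The distribution relation $\sum_\zeta N^k\cL_{k+1}(\zeta)=\cL_{k+1}(1)$ gives
$\sum_\zeta\mu_m(\zeta)=\epsilon_k\chi^m\cL_{k+1}(1).$ Since
$\sum_\zeta\zeta^l=0$ for $0<l<N,$ we obtain
\begin{equation}
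\sum_\zeta\zeta^l\mu_m(\zeta)=\chi_l^{m-1}\sum_\zeta\zeta^l\mu_1(\zeta),\qquad
0\le l<N.
\label{fourier2}\end{equation}

Assume \eqref{cases} and apply Proposition~\ref{primitives} to the family over
$Y^m.$ By (ii), $p^*\bar b_\zeta=dT.$ By (i) there is then an element
$T'\in\cB^{\otimes m}[\eta_1,\eta_2,\dots]$ with $dT'=\bar b_\zeta,$ and after
adding a cocycle to it we may assume that $T-T'$ is exact on $B.$ On $S,$ forms of
positive degree from the base vanish and $\eta_j$ is exact for $j<k.$ So the
coefficient of $\eta_k$ in $T'$ is $\int_ST=\mu_m(\zeta),$ and Lemma~\ref{power}
gives
\begin{equation}
[b_\zeta]=\mu_m(\zeta)[a_k].
\label{powerformula}\end{equation}
If $N\ge2$ we may also forget the action of $G.$ The case $N=1$ then gives
$\sum_\zeta[b_\zeta]=\sum_\zeta\mu_m(\zeta)[a_k],$ so \eqref{powerformula} holds
for $\zeta=1$ as well. Substitute it in \eqref{fourier}, use \eqref{fourier2} and
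divide by $\chi_l^{m-1}.$ Fourier inversion on $G$ yields
$[\beta_k(\HF^\zeta)]=\mu_1(\zeta)[a_k],$ which is \eqref{formula}. The statements
about the spectral flow and the congruence were proved in
Propositions~\ref{flat} and \ref{constant}.\qed

\begin{corollary}\label{group}
If $N\ge3$ and $A$ admits a nonlinearity satisfying \eqref{bound} then
$\Ch(\ind(A))$ is determined by the monodromy of $\HF,$ and so is pulled back from
$B\pi_1(Y).$ If $\pi_1(Y)$ is virtually solvable then $\ind(A)$ is a torsion class.
\end{corollary}

\begin{proof}
For odd $k$ take $\zeta=e^{2\pi i/N}.$ The coefficient in \eqref{formula} is then
non-zero, because $\cL_{k+1}(1)=0$ and $\sum_nn^{-k-1}\sin n\theta>0$ for
$0<\theta<\pi.$ For even $k$ sum over $\zeta,$ which gives the coefficient
$\pm\chi\sum_nn^{-k-1}.$ If $\pi_1(Y)$ is virtually solvable then on a finite cover
the monodromy is triangular, by the Lie--Kolchin theorem. The classes $\beta_k$ are
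additive in extensions and, for $k\ge1,$ vanish on line bundles.
\end{proof}

\section{The index gerbe and hyperbolic volume}\label{Gerbe}

The degree three part of $\Ch(\ind(A))$ is the real Dixmier--Douady class of the
index gerbe, constructed for Dirac operators by Lott \cite{Lo} and for
pseudodifferential families in \cite{MR}. The corresponding Borel class is the
hyperbolic volume. To check the normalization, identify hyperbolic space with the
Hermitian metrics of determinant one on $\bbC^2.$ In normal coordinates at the
identity, $g^{-1}dg=\sum_js_j\,dx_j$ where the $s_j$ are the Pauli matrices. The
trace of its cube is $12i\,dx_1dx_2dx_3,$ so $\beta_1$ is the volume form. For a
flat bundle over a closed oriented $3$-manifold we therefore write
$\vol(\cF)=\int_Y\beta_1(\cF).$ Note also that $\cL_2$ is the restriction to the
unit circle of the Bloch--Wigner dilogarithm $D.$

Let $\|Y\|$ denote the simplicial volume and $v_3$ the volume of the regular ideal
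tetrahedron.

\begin{theorem}\label{volume}
Let $Y$ be a closed oriented $3$-manifold and let $n$ be the value on $Y$ of the
class of the index gerbe of $A.$ If $N\ge3$ and \eqref{bound} holds then
\begin{equation}
\vol(\HF^\zeta)=\epsilon_1N\,D(\zeta)\,n.
\label{vol}\end{equation}
Suppose in addition that, for one $y\in Y,$ the functional $f_y$ is $C^2$ with
non-degenerate critical points, and that the non-zero critical points form $\nu$
orbits of $G.$ Then, for each $N$th root of unity $\zeta,$
\begin{equation}
\nu(\nu^2-1)\,v_3\|Y\|\ge6N\,|D(\zeta)|\,|n|.
\label{count}\end{equation}
\end{theorem}

\begin{proof}
Since $\cL_2(1)=0,$ \eqref{vol} is the case $k=1$ of Theorem~\ref{main}. Bucher,
Burger and Iozzi \cite{BBI} show that the volume class of
$\operatorname{PSL}(d,\bbC)$ has Gromov norm $d(d^2-1)v_3/6.$ If $d_q$ is the rank
of $\HF^\zeta$ in degree $q,$ it follows that
\begin{equation*}
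|\vol(\HF^\zeta)|\le\tfrac16v_3\|Y\|\sum_qd_q(d_q^2-1).
\end{equation*}
It remains to see that $\sum_qd_q\le\nu$ for $\zeta\ne1.$ On $\bbB_R$ the gradient
of $f_y$ is proper, so it is bounded below outside small neighbourhoods of the
critical points. At a critical point the Hessian of $\Phi_y$ is compact. By the
implicit function theorem, the critical points in $\bbB_R$ of the restriction of
$f_y$ to a large spectral subspace are therefore non-degenerate and in equivariant
bijection with those of $f_y.$ Each free orbit contributes one regular
representation to the Morse complex. The origin contributes a trivial
representation, because for $N\ge3$ its negative space is complex. The Morse
inequalities complete the proof.
\end{proof}

For $N=3$ and $\zeta=e^{2\pi i/3}$ the factor $N D(\zeta)$ equals $2v_3,$ the
volume of the figure-eight knot complement. If $N$ is divisible by $6$ we may take
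$\zeta=e^{\pi i/3},$ for which $D(\zeta)=v_3,$ and \eqref{count} gives
$\nu^3\|Y\|\ge6N|n|.$

\section{Families with non-zero index}\label{Examples}

By Corollary~\ref{group}, a non-zero index forces the monodromy to be large, so it
is not evident that the two sides of \eqref{formula} are ever non-zero. We now show
that they can be in every degree.

\begin{theorem}\label{existence}
Let $k,$ $N\ge1$ and let $A$ be a family as in \eqref{family} over $S^{2k+1},$ with
spectrum unbounded above and below. There are a closed connected oriented manifold
$Y$ and a map $Y\longrightarrow S^{2k+1}$ of non-zero degree such that the
pull-back of $A$ admits a nonlinearity satisfying \eqref{bound}, with $\chi\neq0.$
\end{theorem}

For instance $A$ may be the Dirac operator on a circle, twisted by a flat unitary
bundle whose holonomy is given by a generator of $\pi_{2k+1}(\operatorname{U}).$ The
index is then non-zero. By Theorem~\ref{main}, so is $\beta_k(\HF)$ if $k$ is even,
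and so is $\beta_k(\HF^\zeta)$ if $k$ is odd and $\zeta$ is not real.

The construction uses Waldhausen's algebraic K-theory of spaces $\bA(X)$ and the
smooth Whitehead space $\Wh(X),$ the cofibre of the map to $\bA(X)$ from the stable
homotopy of $X_+.$ We quote three results.

\begin{itemize}
\item[(K1)] A fibration with homotopy finite fibres $K_y,$ over a compact manifold,
determines a section of the bundle with fibres $\Wh(K_y),$ the image of its
$\bA$-theory Euler characteristic. A fibre homotopy equivalence over the boundary
with a bundle of compact, tangentially framed, smooth manifolds determines a
null-homotopy of this section over the boundary. If the null-homotopy extends over
the base then so does the smooth bundle, after multiplication by a disc. This is the
converse Riemann--Roch theorem of Dwyer, Weiss and Williams
\cite[\S\S10--12]{DWW}.
\item[(K2)] The functors $\bA$ and $\Wh$ preserve $n$-connected maps for $n\ge2,$
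and the linearization $\bA(BG)\longrightarrow K(\bbZ[G])$ is an isomorphism on
rational homotopy groups in positive degrees \cite{W1}.
\item[(K3)] In each degree, the homology of the group $E_d(\bbZ[G])$ of elementary
matrices is independent of $d$ for large $d$ \cite{vdK}.
\end{itemize}

Call a function on a Hermitian space \emph{conic} if it is $G$-invariant, positively
homogeneous of degree two, and smooth without critical points away from the origin.
By Euler's identity, conic functions on $\bbC^n$ are the same as functions on the
lens space $S(\bbC^n)/G$ with regular value $0.$ Up to a convex choice they are
therefore determined by the smooth domain on which they are non-positive. On $\bbC$
consider the conic function
\begin{equation*}
h_d(x)=|x|^2\cos\big(N(d+1)\arg x\big),
\end{equation*}
whose gradient has degree $1-N(d+1).$

\begin{lemma}\label{extension}
Let $\xi^\pm$ be Hermitian bundles over $S^{2k}$ with trivialized sum, where $\xi^-$
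has rank $l\ge k+3,$ and let $d$ be large. After pulling back by a self-map of
$S^{2k}$ of non-zero degree and adding any large trivial summand to $\xi^+,$ the
family $h_d\oplus Q$ extends to a family of conic functions over a compact connected
oriented manifold $Y_0$ with boundary $S^{2k}.$
\end{lemma}

\begin{proof}
Let $\Delta\longrightarrow S^{2k}$ be the bundle of domains $\{h_d\oplus Q\le0\}$ in
the lens space. The negative set of a sum of homogeneous functions is homotopy
equivalent to the join of the negative sets. So the $G$-cover of $\Delta$ is fibre
homotopy equivalent to the join of $S(\xi^-)$ with $d+1$ free orbits. The
equivariant self-maps of $S^{2l-1}$ are the sections of a sphere bundle over
$S^{2l-1}/G,$ and obstruction theory shows that $\pi_{2k-1}$ of this space is finite.
After a pull-back we may thus assume that $\Delta,$ with its cover, is fibre homotopy
trivial. The fibre is
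\begin{equation*}
K=X\vee\bigvee_dS^{2l},\qquad X=(G*S^{2l-1})/G,
\end{equation*}
and $X$ is the $2l$-skeleton of $BG.$ Let $\Delta'$ be a disc bundle over $\Delta$
with framed vertical tangent bundle. The retraction $K\longrightarrow X$ is
$2l$-connected. By (K1) and (K2), the obstruction to extending $\Delta'$ over a disc,
as a smooth structure on the trivial fibration, is an element
$o\in\pi_{2k+1}\Wh(X).$ It is multiplied by the degree under pull-back.

To cancel it we allow monodromy. Let $\mathcal Z$ be the classifying space of the
self-equivalences of $K$ as a retractive space over $X.$ Its fundamental group is
$\GL_d(\bbZ[G]).$ For $2\le j\le2k+3$ the group $\pi_j(\mathcal Z)$ consists of
matrices over the stable homotopy group $\pi_{j-1}^s(\Omega X_+),$ and so is finite.
Let $\mathcal Z'$ be the cover corresponding to the perfect group $E_d(\bbZ[G]).$ The
tautological map $\mathcal Z'\longrightarrow\bA(X)$ factors through the plus
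construction $\mathcal Z'^+,$ which is simply connected. For large $d,$ (K3) shows
that $\mathcal Z'^+\longrightarrow BE_\infty(\bbZ[G])^+$ is an isomorphism on rational
homology in degrees at most $2k+2.$ By (K2), the first map in
\begin{equation*}
\pi_{2k+1}(\mathcal Z'^+)\otimes\bbQ\longrightarrow\pi_{2k+1}\bA(X)\otimes\bbQ
\longrightarrow\pi_{2k+1}\Wh(X)\otimes\bbQ
\end{equation*}
is therefore an isomorphism. The second is onto because $H_{2k}(X;\bbQ)=0.$

Choose a map $S^{2k+1}\longrightarrow\mathcal Z'^+$ whose image is a positive multiple
of $o.$ The pull-back of $\mathcal Z'\longrightarrow\mathcal Z'^+$ is a space with the
homology of $S^{2k+1}.$ By Thom's theorem a non-zero multiple of its top class is
represented by a closed connected oriented manifold $Y_1.$ By Hopf's theorem the
composite $Y_1\longrightarrow\mathcal Z'\longrightarrow\Wh(X)$ is homotopic to the
collapse onto the top cell followed by $j\,o,$ for some integer $j\ne0.$

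Let $Y_0$ be the complement in $Y_1$ of an open disc on which the map to $\mathcal Z'$
is constant. Over $Y_0$ we have a fibration with fibre $K,$ trivialized on the boundary
and retracting onto $X.$ The image in $\bA(X)$ of its Euler characteristic is the
retractive space $K\sqcup X.$ The additivity theorem \cite{W3}, applied to the cofibre
sequence $X\sqcup X\longrightarrow K\sqcup X\longrightarrow K,$ shows that this differs
from the tautological map by a constant. Place over $\partial Y_0$ the pull-back of
$\Delta'$ by a map of degree $\pm j.$ For the appropriate sign the total obstruction in
$[Y_0/\partial Y_0,\Wh(X)]$ vanishes. By (K1) this bundle, multiplied by a disc, extends
to a bundle $\Delta''$ of compact smooth manifolds over $Y_0.$ The $G$-cover extends as
well, by means of the retraction onto $X.$

For large $n$ the map classifying this cover is homotopic to a fibrewise embedding of
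$\Delta''$ in $S(\bbC^n)/G.$ By general position we may take it to be the standard
embedding on $\Delta$ over the boundary. Tubular neighbourhoods, with corners rounded,
form a bundle of smooth domains over $Y_0.$ Over the boundary $\Delta''$ is a disc bundle
over $\Delta,$ so there these domains are tubular neighbourhoods of $\Delta.$ So are the
domains $\{h_d\oplus Q\oplus\frac12|z'|^2\le0\},$ where $z'$ denotes the added variables.
The two families are thus isotopic, and can be made equal by a modification in a collar
of $\partial Y_0.$ Extending the defining functions gives the required conic functions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{existence}]
Pull $A$ back by a smooth map $D^{2k+1}\longrightarrow S^{2k+1}$ of degree one which is
constant near the boundary, and choose a section $A+q$ of $\cA$ over the disc. As in
\S\ref{Trans}, we may assume that over the boundary $q$ is supported in a fixed spectral
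subspace $V.$ Let $J=\sign(C(A+q)).$ Enlarging $V,$ we can write
$V=\bbC e\oplus\xi^+\oplus\xi^-$ over the boundary, where $e$ is a constant unit vector
with $Je=e,$ $J=\pm1$ on $\xi^\pm,$ and $\xi^-$ has rank at least $k+3.$ The unit sphere
of an infinite-dimensional Hilbert space is contractible, so $e$ extends over the disc as
a unit section with $Je=e.$ Over the disc set
\begin{equation*}
f(xe+u')=h_d(x)+\tfrac12\langle Ju',u'\rangle,\qquad x\in\bbC,\ u'\perp e.
\end{equation*}
Over the boundary this is the sum of $h_d\oplus Q$ on $V$ and of the constant form
$\frac12\langle\sign(L)u,u\rangle$ on $V^\perp.$

Now apply Lemma~\ref{extension}. The pull-back there extends to a self-map of the disc,
and adding a trivial summand to $\xi^+$ amounts to enlarging $V.$ Let
$Y=Y_0\cup D^{2k+1},$ mapped to $S^{2k+1}$ so that $Y_0$ goes to a point. Over $Y_0$ let
$f$ be the sum of the conic functions on $V$ and the same form on $V^\perp.$ The
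difference $\Phi=f-\frac12\langle Lu,u\rangle$ is a compact quadratic form plus a function
of finitely many variables, so it is a nonlinearity. By homogeneity $\|\nabla f(u)\|$ is
bounded below by a positive multiple of $\|u\|,$ which gives \eqref{bound}. Finally
$\chi=1-N(d+1)\neq0.$
\end{proof}

The plus construction is used in a similar way by Klein and Williams \cite{KW}, following
a suggestion of Dwyer, to produce fibrations which have no compact fibre smoothing. In
the construction above that obstruction is absorbed by the index of $A.$

\begin{remark}
The nonlinearities in Theorem~\ref{existence} are non-local, as are the smoothing
perturbations of the linear theory. We do not know whether a family with rationally
non-zero index and $\chi\neq0$ can satisfy \eqref{bound} with a local potential.
\end{remark}

\end{document}
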